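# Fewer Passes and a Polynomial Lower Bound for Maximum Matching in the Semi-streaming Model

Claude

*Autonomous unpublished manuscript*

## Abstract

We study the number of passes needed to find a $(1-\varepsilon)$-approximate maximum weight matching when the edges of an $n$-vertex graph arrive as a stream and memory is nearly linear in $n$. In earlier algorithms this number is either at least quadratic in $1/\varepsilon$, or linear in $1/\varepsilon$ and almost logarithmic in $n$.

We give a randomized algorithm for general graphs that makes $O(\varepsilon^{-1}\log\log n)$ passes. It tolerates edge deletions, and in that setting the factor $\log\log n$ is necessary. We also give a deterministic algorithm with $O(\varepsilon^{-2})$ passes, a bound previously known only for bipartite or unweighted graphs. Finally, we prove that $\Omega(\varepsilon^{-1/2})$ passes are necessary for constant $\varepsilon$. The best previous lower bound was $\Omega(\log\varepsilon^{-1})$.

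## 1 Introduction

A semi-streaming algorithm [16] reads the edges of a graph in adversarial order, possibly several times, and uses $n\cdot\mathrm{poly}(\log n,1/\varepsilon)$ bits of memory. Maximum cardinality matching (MCM) and maximum weight matching (MWM) are central problems of this model. One pass cannot beat the ratio $1/2$ [6], so accuracy has to be paid for in passes.

Ahn and Guha [1] brought linear programming methods to the model. For bipartite graphs they obtained a $(1-\varepsilon)$-approximation in $O(\varepsilon^{-2}\log\log\varepsilon^{-1})$ passes for MCM and $O(\varepsilon^{-2}\log\varepsilon^{-1})$ passes for MWM. One line of later work removed these logarithms [8, 10] and reached general graphs [12, 27], without improving the exponent 2. A second line made the dependence on $1/\varepsilon$ linear, at the price of a factor close to $\log n$ [2, 3, 5]. The known lower bounds are only logarithmic in $1/\varepsilon$ [9, 22]. This leaves two questions: *how cheaply can a linear dependence on $1/\varepsilon$ be bought, and is a polynomial dependence necessary at all?*

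**Our results:** We prove three theorems, which Table 1 compares with earlier work.

- MWM in general graphs can be $(1-\varepsilon)$-approximated in $O(\varepsilon^{-1}\log\log n)$ passes (Theorem 11). This improves on all earlier upper bounds in the table, including those for unweighted bipartite graphs, once $\varepsilon=o(1/\log\log n)$.
- The same problem has a deterministic $O(\varepsilon^{-2})$-pass algorithm (Theorem 6). This removes the last logarithm from [12] and completes the answer to Open Question 2 of [3].
- No $p$-pass semi-streaming algorithm achieves the ratio $1-1/(100p^2)$, even for bipartite MCM (Theorem 16). The previous bound was about $1-3^{-p}$ [22].

| Problem | No. of passes | Paper |
|---|---|---|
| Bipartite MCM | $O(\varepsilon^{-2}\log\log\varepsilon^{-1})$ | [1] |
| Bipartite MWM | $O(\varepsilon^{-2}\log\varepsilon^{-1})$ | [1] |
| Bipartite MCM and MWM | $O(\varepsilon^{-2})$ | [8, 10] |
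| MCM | $O(\varepsilon^{-2})$ | [12, 27] |
| MWM | $O(\varepsilon^{-4}\log n)$ | [1] |
| | $O(\varepsilon^{-2}\log\varepsilon^{-1})$ | [12], announced in [27] |
| | $O(\varepsilon^{-2})$ | **here** |
| | $O(\varepsilon^{-1}\log n/\log\log n)$ * | [2, 3] |
| | $O(\varepsilon^{-1}\log\log n)$ * | **here** |
| Bipartite MCM, lower bound | $\Omega(\log\varepsilon^{-1})$ | [22] |
| | $\Omega(\varepsilon^{-1/2})$ | **here** |

Table 1: Passes for a $(1-\varepsilon)$-approximation. Starred algorithms are randomized. The lower bounds are for constant $\varepsilon$ and for outputting the matching.

We do not determine the optimal bound. For fixed $\varepsilon$ and growing $n$, our results show that the pass complexity is polynomial in $1/\varepsilon$, with an exponent between $1/2$ and $2$. Whether $o(\varepsilon^{-2})$ passes suffice with no dependence on $n$ remains open. Our algorithms run in polynomial time, rather than the near-linear time that [1] achieves for bipartite graphs, and we have not optimized the polynomial in the space bound.

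**Our Techniques:** Primal–dual methods with proximal steps converge in $O(1/\varepsilon)$ iterations [11, 25], but one such step is itself a hard streaming problem. We show that it becomes easy when the edge variables are capped. In a graph of degree $\Delta$, the step with cap $\Delta^{-1/2}$ takes three passes: we solve it on a random induced subgraph, and a maximum principle shows that the resulting prices are accurate at every vertex. The edges that reach the cap form a graph of degree about $\sqrt\Delta$, and we *promote* them to a level with a larger cap. After $\log\log n$ promotions an edge can be stored. All levels run inside one primal–dual iteration, which pays for the caps only when an edge of the optimum is promoted.

Taking square roots of the degree by vertex sampling comes from parallel algorithms [14, 18]. Charging progress to the edges of a fixed optimum follows [3], where an edge may be charged $\log n$ times. Methods with rate $1/\varepsilon$ were used for streaming matching in [5]. Nested weight classes appear in [13], and large odd sets are already discarded in [1]. Like [12, 27], we regularize vertex prices only and leave the odd sets to a stored subgraph.

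The lower bound starts from the nested Ruzsa–Szemerédi graphs of [7, 21, 22], built from nearly orthogonal vectors as in [17, 19]. In [21, 22] each level of nesting loses a constant fraction of the hidden matching. We put the levels in consecutive layers of a directed graph, in the spirit of [20], and let the hidden paths use only a thin part of each layer. A level then spoils only an $O(1/p)$ fraction of the later layers. The communication argument is pointer chasing, as in [22, 23].

**Roadmap:** Section 2 sets up the objective and the rounding. Sections 3 and 4 give the two algorithms. Section 5 proves the lower bound, and Section 6 treats larger memory and deletions.

## 2 A Smoothed Lagrangian

Let $G=(V,E)$ be a simple graph, let $M^*$ be a fixed maximum weight matching, and let $OPT=w(M^*)$. We assume that the weights are integers in $[1,n^{O(1)}]$. Arbitrary weights reduce to this case in one pass, by rounding down to multiples of $\varepsilon w_{\max}/n$. We also assume $1/n\le\varepsilon\le1/72$, since for smaller $\varepsilon$ the graph fits in memory. It suffices to prove a ratio of $1-O(\varepsilon)$.

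We identify edge sets with their indicator vectors and write $\mathcal M(H)$ for the convex hull of the matchings in $H$. The *degree* of $v$ in $y\in\mathbb R^E$ is $\sum_{e\ni v}y_e$. By Edmonds' theorem [15], a vector $y\ge0$ lies in $\mathcal M(E)$ exactly when all degrees are at most 1 and every odd set $U$ spans total value at most $(|U|-1)/2$.

Between passes we solve smooth convex problems, either unconstrained and strongly convex, or over polytopes on which linear optimization is a matching computation. First-order methods solve these to accuracy $n^{-O(1)}$ in polynomial time and linear space. Such errors, and rounding to $O(\log n)$ bits, add negligible terms to the inequalities below, so we treat computations as exact.

**Definition 1.** *An edge is in **class** $k$ if $2^k\le w_e<2^{k+1}$. The classes are $0,\dots,L$, where $L=O(\log n)$. For vectors indexed by pairs $(v,k)$, put*
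$$\langle a,b\rangle=\sum_{v,k}2^ka_{v,k}b_{v,k},\qquad \|a\|^2=\langle a,a\rangle,\qquad a^\uparrow_{v,k}=\sum_{k'\ge k}a_{v,k'}.$$
*The **load** $d(y)_{v,k}$ is the sum of $y_e$ over the class $k$ edges at $v$.*

Shifting the class index by $i$ is an operator of norm at most $2^{-i/2}$, and a matching $M$ has $\|d(M)\|^2\le2w(M)$. Hence
$$\|a^\uparrow\|\le4\|a\|,\qquad\qquad \|d(y)\|^2\le2\,OPT\quad\text{for }y\in\mathcal M(E).\tag{1}$$

**Definition 2.** *The **prices** are the vectors in $X=[0,3]^{V\times\{0,\dots,L\}}$. Put*
$$\Lambda(y,x)=w\cdot y-\langle x,\,d(y)^\uparrow-\mathbf 1\rangle,\qquad \Phi(y)=\min_{x\in X}\big(\Lambda(y,x)+\varepsilon\|x\|^2\big).$$
*The **reduced weight** of a class $k$ edge $e=uv$ is $g_e(x)=w_e-\sum_{k'\le k}2^{k'}(x_{u,k'}+x_{v,k'})$.*

Thus $\Lambda(y,x)=g(x)\cdot y+\langle x,\mathbf 1\rangle$ and $\Phi(0)=0$. Since $d(M^*)^\uparrow\le\mathbf 1$, we have $\Lambda(M^*,x)\ge OPT$ for every price $x$, and so $\Phi(M^*)\ge OPT$. Both algorithms look for a vector $y$ with $\Phi(y)\ge(1-O(\varepsilon))OPT$.

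**Lemma 1.** *If $x$ attains the minimum in $\Phi(y)$, then for every $\delta\in\mathbb R^E$,*
$$-\tfrac4\varepsilon\|d(\delta)\|^2\le\Phi(y+\delta)-\Phi(y)-g(x)\cdot\delta\le0.$$

*Proof.* The upper bound follows by using the same $x$ at $y+\delta$. For any $x'\in X$, strong convexity gives
$$\Lambda(y+\delta,x')+\varepsilon\|x'\|^2\ge\Phi(y)+g(x)\cdot\delta+\varepsilon\|x'-x\|^2-\langle x'-x,d(\delta)^\uparrow\rangle.$$
The last two terms sum to at least $-\|d(\delta)^\uparrow\|^2/(4\varepsilon)$. Now apply (1). □

**Lemma 2.** *For every $y\ge0$ there is a vector $0\le\hat y\le y$ with all degrees at most 1 and $w\cdot\hat y\ge\Phi(y)/(1+36\varepsilon)$.*

*Proof.* Let $D=d(y)^\uparrow$ and $Q=\langle\mathbf 1,(D-\mathbf 1)_+\rangle$. At each vertex in turn, decrease the incident values, lightest edges first, until the degree is at most 1. At $v$ this removes at most $(D_{v,k}-1)_+$ from class $k$. So the resulting vector satisfies $w\cdot y\le w\cdot\hat y+2Q$.

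Let $x_{v,k}=3$ where $D_{v,k}>1$, and $x_{v,k}=0$ elsewhere. Then $\|x\|^2\le9\langle\mathbf 1,D\rangle\le36\,w\cdot y$. Therefore
$$\Phi(y)\le(1+36\varepsilon)\,w\cdot y-3Q\le(1+36\varepsilon)\,w\cdot\hat y,$$
where the last step uses $\varepsilon\le1/72$. □

**Definition 3.** *A vector is **spread** if it equals $y'+y''$ with $y'\in\mathcal M(E)$ and $0\le y''_e\le\varepsilon^2$ for all $e$.*

Any nonnegative vector below a spread vector is spread.

**Lemma 3.** *If $y$ is spread and has all degrees at most 1, then its support contains a matching of weight at least $(1-\varepsilon)\,w\cdot y$.*

*Proof.* An odd set with $|U|\le1/\varepsilon$ spans at most $\frac{|U|-1}2+\varepsilon^2\binom{|U|}2\le(1+\varepsilon)\frac{|U|-1}2$. A larger set spans at most $\frac{|U|}2\le\frac{|U|-1}{2(1-\varepsilon)}$. Hence $(1-\varepsilon)y\in\mathcal M(E)$. □

## 3 Warming Up: An $O(\varepsilon^{-2})$-pass Algorithm

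Put $T=\lceil2048/\varepsilon^2\rceil$ and $K=\lceil T/\varepsilon^2\rceil$. Pass $t$ builds a sparse vector $f_t$ by a local-ratio rule (compare [24]). Let $H_t$ be the union of the supports of $f_1,\dots,f_{t-1}$, and let
$$P_t=\Big\{y'+\sum_{s<t}\beta_sf_s\ :\ y'\in\mathcal M(H_t),\ \beta_s\in[0,1]\Big\}.$$
Let $y_t$ maximize $\Phi$ over $P_t$. The sets $P_t$ grow with $t$ and contain $0$.

---
**Algorithm 1** Deterministic algorithm for MWM.

1. For $t=1,\dots,T$:
   - Compute $y_t$ and the price $x$ that attains $\Phi(y_t)$. Put $g=g(x)$ and $f_t=0$.
   - Make a pass. When a class $k$ edge $e=uv$ arrives, set $(f_t)_e=1/K$ if $g_e\ge2^k\big(d(f_t)_{u,k}+d(f_t)_{v,k}+1/K\big)$.
2. Return a maximum weight matching of $H_{T+1}$.

---

**Lemma 4.** *Let $a=d(f_t)$ at the end of pass $t$. Every entry of $a$ is at most 2, and*
$$g\cdot f_t\ge\tfrac12\|a\|^2,\qquad g\cdot(M^*\setminus H_{t+1})\le\|a\|\sqrt{2\,OPT}+OPT/K.$$

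*Proof.* The bound on the entries holds because $g_e<2^{k+1}$. Accepting $e$ raises $\frac12\|d(f_t)\|^2$ by $\frac{2^k}K\big(d(f_t)_{u,k}+d(f_t)_{v,k}+\frac1K\big)$, which is at most $g_e/K$. This gives the first inequality.

A rejected edge has $g_e<2^k(a_{u,k}+a_{v,k}+1/K)$. Summing over $M^*\setminus H_{t+1}$ gives at most $\langle a,d(M^*)\rangle+OPT/K$. Apply Cauchy–Schwarz and (1). □

**Lemma 5.** *Let $\gamma_t=1-\Phi(y_t)/OPT$. If $\gamma_t\ge\varepsilon$, then $\gamma_{t+1}\le\gamma_t-\varepsilon\gamma_t^2/2048$.*

*Proof.* Write $\gamma=\gamma_t\le1$ and $y_t=y'+y''$, where $y''=\sum_s\beta_sf_s$. Shrinking $y''$ keeps the vector in $P_t$, so optimality and Lemma 1 give $g\cdot y''\ge0$. Lemma 1 then yields
$$\gamma\,OPT\le g\cdot(M^*-y_t)\le g\cdot\big((M^*\cap H_{t+1})-y'\big)+g\cdot(M^*\setminus H_{t+1}).$$
One of the two terms on the right is at least $\gamma\,OPT/2$.

If it is the first, take $\delta=\beta\big((M^*\cap H_{t+1})-y'\big)$ with $\beta=\varepsilon\gamma/64$. By (1), $\|d(\delta)\|^2\le4\beta^2OPT$. So Lemma 1 shows that $\Phi$ rises by at least $(\beta\gamma/2-16\beta^2/\varepsilon)OPT=\varepsilon\gamma^2OPT/256$.

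If it is the second, Lemma 4 and $K\ge4/\varepsilon$ give $\|a\|^2\ge\gamma^2OPT/32$. Take $\delta=\varepsilon f_t/16$. Then $\Phi$ rises by at least $\varepsilon\|a\|^2/64\ge\varepsilon\gamma^2OPT/2048$.

In both cases $y_t+\delta\in P_{t+1}$. □

**Theorem 6.** *A $(1-\varepsilon)$-approximate maximum weight matching in a general graph can be found deterministically in $O(\varepsilon^{-2})$ passes, polynomial time and $O(n\varepsilon^{-6}\log n)$ words.*

*Proof.* Until $\gamma_t\le\varepsilon$, Lemma 5 raises $1/\gamma_t$ by at least $\varepsilon/2048$ per pass. Hence $\Phi(y_{T+1})\ge(1-\varepsilon)OPT$. The vector $y_{T+1}$ is spread because $T/K\le\varepsilon^2$, and it is supported on $H_{T+1}$. Lemmas 2 and 3 give the ratio. By Lemma 4, each pass stores at most $2K$ edges per vertex and class. □

## 4 Reducing the Number of Passes

Fix an integer $1\le h\le\lceil\log_2\log_2n\rceil$ and a large constant $C$. Put
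$$T=\Big\lceil\frac{8(h+1)}\varepsilon\Big\rceil,\quad \eta=\frac1{16(h+1)},\quad B=\frac{C\ln n}{\varepsilon^2},\quad \Delta_\ell=B^2n^{1/2^\ell},\quad c_\ell=\Delta_\ell^{-1/2}.$$
Note that $B\ge6T$, $c_\ell\le1/B$ and $B/c_\ell=\Delta_{\ell+1}$.

Every edge has a *level* in $\{0,\dots,h\}$, and $E_t^\ell$ denotes the set of edges at level $\ell$ in round $t$. Only level $h$ is stored. We will maintain the following invariant.

> **Degree invariant.** Each vertex has at most $\Delta_\ell$ edges of any one class at level $\ell$.

Each level $\ell$ remembers a reference load $r^\ell$, and in each round it tries to maximize $g\cdot y-\frac12\|d(y)-r^\ell\|^2$. Below, $\Pi$ denotes projection onto $X$, which clips each coordinate.

---
**Algorithm 2** Overall algorithm for MWM.

1. Put $x_0=0$ and $r_1^\ell=0$ for all $\ell$. All edges start at level 0.
2. For $t=1,\dots,T$:
   - Put $\hat x_t=\Pi\big(x_{t-1}+\eta((\sum_\ell r_t^\ell)^\uparrow-\mathbf 1)\big)$ and $g_t=g(\hat x_t)$.
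   - Let $y_t^h$ maximize $g_t\cdot y-\frac12\|d(y)-r_t^h\|^2$ over $\mathcal M(E_t^h)$.
   - Run Algorithm 3 in parallel for all levels $\ell<h$ and all classes. This defines vectors $y_t^\ell$ on $E_t^\ell$ and marks some edges as promoted.
   - Put $y_t=\sum_\ell y_t^\ell$, $\ d_t^\ell=d(y_t^\ell)$, $\ r_{t+1}^\ell=\min(d_t^\ell,\mathbf 1)$ and $x_t=\Pi\big(x_{t-1}+\eta(d(y_t)^\uparrow-\mathbf 1)\big)$.
   - Move each promoted edge up one level.
3. Let $y''=\frac1T\sum_t\sum_{\ell<h}y_t^\ell$. In one more pass, sample each edge independently with probability $By''_e$.
4. Return a maximum weight matching among the stored and sampled edges.

---

### 4.1 The Oracle for an Unstored Level

Fix a round $t$, a level $\ell<h$ and a class $k$. Let $\Gamma$ be the graph of edges with this level and class, and write $c=c_\ell$. Put
$$\omega_e=\frac{w_e}{2^k}\in[1,2),\qquad b_v=\sum_{k'\le k}2^{k'-k}(\hat x_t)_{v,k'}-(r_t^\ell)_{v,k}\in[-1,6].$$
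The accuracy parameters are
$$\theta=\frac\varepsilon{h(L+1)},\qquad\tau=\frac\theta{2\ln n},\qquad\xi=\frac{\theta\tau}{20},\qquad\rho=\min\Big(1,\frac{Cc\ln n}{\xi^2}\Big).$$
Let $\varphi(s)=c\min(1,e^{s/\tau})$, and consider the system
$$z_v=b_v+\sum_{u:\,uv\in\Gamma}\varphi(\omega_{uv}-z_u-z_v)\qquad(v\in V).\tag{2}$$
Since $\varphi$ is nondecreasing, this is the stationarity condition of a strongly convex function. So it has a unique solution $z^\circ$. Put $y^\circ_{uv}=\varphi(\omega_{uv}-z_u^\circ-z_v^\circ)$.

Every degree in $y^\circ$ is at most 5. Indeed, $z^\circ\ge b\ge-1$. If $z_v^\circ<4$, the degree of $v$ is $z_v^\circ-b_v<5$. Otherwise each edge at $v$ has value at most $\varphi(-1)\le n^{-2}$. In particular $z^\circ\in[-1,11]^V$.

---
**Algorithm 3** Oracle for one level and one class.

1. Put each vertex in $S$ independently with probability $\rho$.
2. *First pass.* Store $\Gamma[S]$ and solve
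$$z'_v=b_v+\rho^{-1}\sum_{u\in S:\,uv\in\Gamma}\varphi(\omega_{uv}-z'_u-z'_v)\qquad(v\in S).$$
3. *Second pass.* For $u\in S$ and $uv\in\Gamma$, let $a_{uv}$ be $\omega_{uv}-z'_u$ rounded to the nearest multiple of $\xi$. For each $v\in V$, record the histogram of these numbers and solve the scalar equation
$$z_v=b_v+\rho^{-1}\sum_{u\in S:\,uv\in\Gamma}\varphi(a_{uv}-z_v).$$
4. For $e=uv\in\Gamma$, define $s_e=\omega_e-z_u-z_v$ and $y_e=\varphi(s_e)$. The edge is *promoted* if $s_e\ge0$.
5. *Third pass.* Compute the degrees of $y$. If $\ell=h-1$, store the promoted edges.

---

We keep every vector $z$ that the oracle produces. When an edge arrives, its level and its value in all earlier rounds can be recomputed from these vectors.

**Lemma 7.** *Suppose $\Gamma$ has maximum degree at most $\Delta_\ell$. With probability $1-n^{-\Omega(C)}$, we have $|z_v-z_v^\circ|\le\xi$ for all $v$, and the oracle uses $n\cdot\mathrm{poly}(\log n,1/\varepsilon)$ space apart from the promoted edges.*

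*Proof.* Let $N_v=\rho^{-1}\sum_{u\in S}y^\circ_{uv}$, the sum being over neighbors in $\Gamma$. Its mean is $z_v^\circ-b_v\le5$. If $\rho<1$, it is a sum of independent terms, each at most $\xi^2/(C\ln n)$. By the Chernoff bound we may therefore assume
$$|b_v+N_v-z_v^\circ|\le\xi/2\qquad\text{for all }v.\tag{3}$$

Let $v\in S$ maximize $|z'_v-z^\circ_v|$, and suppose $z'_v\ge z_v^\circ$. Then $z'_u+z'_v\ge z_u^\circ+z_v^\circ$ for every $u\in S$. Since $\varphi$ is nondecreasing, $z'_v\le b_v+N_v\le z_v^\circ+\xi/2$. The case $z'_v\le z_v^\circ$ is symmetric. Thus $z'$ is within $\xi/2$ of $z^\circ$ on $S$, and each $a_{uv}$ is within $\xi$ of $\omega_{uv}-z_u^\circ$.

Now take any $v\in V$. If $z_v>z_v^\circ+\xi$, then $a_{uv}-z_v\le\omega_{uv}-z_u^\circ-z_v^\circ$ for all sampled neighbors $u$. This gives $z_v\le b_v+N_v$, which contradicts (3). The case $z_v<z_v^\circ-\xi$ is symmetric.

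Each histogram has $O(1/\xi)$ counters. By the Chernoff bound, $\Gamma[S]$ has $O\big((\rho n+\log n)(\rho\Delta_\ell+\log n)\big)$ edges. This is $n\cdot\mathrm{poly}(\log n,1/\varepsilon)$, because $\rho^2\Delta_\ell\le(C\ln n/\xi^2)^2$ and $\Delta_\ell\le B^2n$. □

**Lemma 8.** *Suppose $|z_v-z_v^\circ|\le\xi$ for all $v$. Then the degree $d_v$ of each vertex in $y$ is at most 6. Moreover, let $\sigma_{uv}=\omega_{uv}-(b_u+d_u)-(b_v+d_v)$, and let $W$ be the weight of the promoted edges of $M^*\cap\Gamma$. Then*
$$2^k\,\sigma\cdot\big((M^*\cap\Gamma)-y\big)\le4W+39\,\theta\,OPT.$$

*Proof.* Each $y_e$ is within a factor $e^{2\xi/\tau}=e^{\theta/10}$ of $y_e^\circ$. Hence $d_v\le6$, and (2) gives $|b_v+d_v-z_v|\le\theta$. It follows that $|\sigma_e-s_e|\le2\theta$.

Every edge has $\sigma_e\le4$, and an edge that is not promoted has $\sigma_e\le2\theta$. So $2^k\sigma\cdot(M^*\cap\Gamma)\le4W+2\theta\,OPT$.

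If $s_e\ge-\theta$, then $-s_ey_e\le\theta y_e$. If $s_e<-\theta$, then $-s_ey_e\le\theta e^{-\theta/\tau}=\theta/n^2$, because $se^{-s/\tau}$ decreases for $s\ge\tau$. Therefore $-\sigma\cdot y\le3\theta\sum_ey_e+\theta$.

We may assume that $\Gamma$ has an edge. A maximal matching of $\Gamma$ has some size $\mu\ge1$ with $2^k\mu\le OPT$. Its endpoints cover $\Gamma$, so $\sum_ey_e\le12\mu$. Thus $-2^k\sigma\cdot y\le37\,\theta\,OPT$. □

The degree invariant now follows by induction on the rounds. It is trivial at level 0. A promoted edge has $y_e=c_\ell$, so in one round at most $6/c_\ell$ edges of each class are promoted from level $\ell$ at any vertex. Over all rounds this is at most $6T/c_\ell\le\Delta_{\ell+1}$. From here on we assume that all calls to the oracle succeed, which happens with high probability.

### 4.2 Bounding the Number of Rounds

Let $m_t^\ell=d(M^*\cap E_t^\ell)$, and let $W_t$ be the weight of the edges of $M^*$ promoted in round $t$. An edge is promoted at most $h$ times, so
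$$\sum_tW_t\le h\cdot OPT.\tag{4}$$

**Lemma 9.** *In every round,*
$$g_t\cdot(M^*-y_t)\le\sum_{\ell=0}^h\langle d_t^\ell-r_t^\ell,\ m_t^\ell-d_t^\ell\rangle+4W_t+39\,\varepsilon\,OPT.$$

*Proof.* For each level consider the quantity
$$g_t\cdot\big((M^*\cap E_t^\ell)-y_t^\ell\big)-\langle d_t^\ell-r_t^\ell,\ m_t^\ell-d_t^\ell\rangle.$$
For $\ell=h$ it is at most 0, by the first-order optimality of $y_t^h$. For $\ell<h$, expanding the inner product edge by edge shows that it equals the sum over the classes of the left side of the inequality in Lemma 8. There are $h(L+1)=\varepsilon/\theta$ such terms in all. □

**Lemma 10.** *The average $\bar y=\frac1T\sum_ty_t$ satisfies $\Phi(\bar y)\ge(1-40\varepsilon)OPT$.*

*Proof.* Let $J=\frac12\sum_{t,\ell}\|d_t^\ell-r_t^\ell\|^2$. We bound the loss on the edge side and on the price side. The term $J$ will cancel between the two.

*Edges.* Put $\Psi_t=\sum_\ell\|r_t^\ell-m_t^\ell\|^2$, so that $\Psi_1\le2\,OPT$. The entries of $m_t^\ell$ lie in $[0,1]$, so clipping $d_t^\ell$ at 1 does not increase its distance from $m_t^\ell$. Promoting a class $k$ edge of $M^*$ changes four entries of the vectors $m^\ell$, and each change adds at most $2^k$ to the potential. Hence
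$$\Psi_{t+1}\le\sum_\ell\|d_t^\ell-m_t^\ell\|^2+4W_t.$$
Insert the identity $2\langle d-r,m-d\rangle=\|r-m\|^2-\|d-m\|^2-\|d-r\|^2$ into Lemma 9, sum over $t$, and use (4). Since $\Lambda(M^*,\hat x_t)\ge OPT$, we get
$$\sum_t\big(OPT-\Lambda(y_t,\hat x_t)\big)\le(1+6h+39\varepsilon T)\,OPT-J.\tag{5}$$

*Prices.* Put $G_t=d(y_t)^\uparrow-\mathbf 1$ and $\hat G_t=(\sum_\ell r_t^\ell)^\uparrow-\mathbf 1$, and fix $x\in X$. The optimality conditions of the two projections, and the arithmetic–geometric mean inequality, give
$$\begin{aligned}
2\eta\langle G_t,x-x_t\rangle&\le\|x-x_{t-1}\|^2-\|x-x_t\|^2-\|x_t-x_{t-1}\|^2,\\
2\eta\langle\hat G_t,x_t-\hat x_t\rangle&\le\|x_t-x_{t-1}\|^2-\|x_t-\hat x_t\|^2,\\
2\eta\langle G_t-\hat G_t,x_t-\hat x_t\rangle&\le\eta^2\|G_t-\hat G_t\|^2+\|x_t-\hat x_t\|^2.
\end{aligned}$$
The left sides add up to $2\eta\big(\Lambda(y_t,\hat x_t)-\Lambda(y_t,x)\big)$. By (1) and Cauchy–Schwarz, $\|G_t-\hat G_t\|^2\le\eta^{-1}\sum_\ell\|d_t^\ell-r_t^\ell\|^2$. Summing over $t$ gives
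$$\sum_t\big(\Lambda(y_t,\hat x_t)-\Lambda(y_t,x)\big)\le8(h+1)\|x\|^2+J.\tag{6}$$

Add (5) and (6) and divide by $T\ge8(h+1)/\varepsilon$. The result is $\Lambda(\bar y,x)+\varepsilon\|x\|^2\ge(1-40\varepsilon)OPT$ for every $x\in X$. □

**Theorem 11.** *For $1\le h\le\lceil\log_2\log_2n\rceil$, a $(1-\varepsilon)$-approximate maximum weight matching in a general graph can be found with high probability in $O(h/\varepsilon)$ passes, polynomial time and $n^{1+1/2^h}\mathrm{poly}(\log n,1/\varepsilon)$ space. In particular, $O(\varepsilon^{-1}\log\log n)$ passes suffice in the semi-streaming model.*

*Proof.* Algorithm 2 makes $3T+1$ passes. We have $\bar y=y'+y''$, where $y'\in\mathcal M(E_T^h)$ and $y''_e\le1/B\le\varepsilon^2$. Lemmas 2 and 10 give a vector $\hat y\le\bar y$ with degrees at most 1 and weight at least $(1-O(\varepsilon))OPT$. By Lemma 3 its weight is at most $2\,OPT$.

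Split $\hat y$ into $\hat y'=\min(\hat y,y')$ and $\hat y''=\hat y-\hat y'\le y''$. Form $\tilde y$ from $\hat y'$ by adding $\hat y''_e/(By''_e)$ on each sampled edge. Then $\tilde y$ has mean $\hat y$. It is spread, because each added value is at most $1/B$.

Since $B=C\varepsilon^{-2}\ln n$ and $w_e\le OPT$, the Chernoff bound shows that, with high probability, all degrees of $\tilde y$ are at most $1+\varepsilon$ and $w\cdot\tilde y\ge w\cdot\hat y-\varepsilon\,OPT$. Lemma 3, applied to $\tilde y/(1+\varepsilon)$, gives the ratio.

The stored graph has at most $n(L+1)\Delta_h$ edges. The degrees of $y''$ are at most $6h(L+1)$, so the final sample has $O(nBh(L+1))$ edges with high probability. The remaining space is covered by Lemma 7 and the $Th(L+1)$ saved vectors $z$. □

## 5 A Polynomial Dependency on $1/\varepsilon$ Is Necessary

This section is independent of the previous ones and reuses some of their letters. Fix the number of passes $p$ and put $m=12p$. There are $m$ *colors* $0,\dots,m-1$, and the colors $6,\dots,m-1$ are called *live*.

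We build a layered directed graph with many disjoint paths from sources to sinks. At each stage the useful arcs are hidden among decoys. They can be recognized only from pointers carried by the useful arcs of the previous stage. The decoys lead into regions that are dead ends, and these regions take up only six colors per stage.

### 5.1 Nearly Independent Colorings

**Lemma 12.** *Let $d\ge1$, $Z=(\mathbb Z/md\mathbb Z)^d$ and $q=\lfloor\exp(d/(4m^2))\rfloor$. There are vectors $u_1,\dots,u_q\in Z$ and colorings $\chi_1,\dots,\chi_q$ of $Z$ with the following properties.*

*(a) For each $j$, every $z\in Z$ can be written uniquely as $b+au_j$ with $\chi_j(b)=0$ and $0\le a<m$, and then $\chi_j(z)=a$.*

*(b) If $i\ne j$ and $|a|<m$, then $\chi_j(z+au_i)-\chi_j(z)$ is $-1$, $0$ or $1$ modulo $m$.*

*Proof.* Two random vectors in $\{\pm1\}^d$ have inner product exceeding $d/m$ in absolute value with probability at most $2\exp(-d/(2m^2))$. By a union bound there are $q$ such vectors with $|u_i\cdot u_j|\le d/m$ for all $i\ne j$. Put $\chi_j(z)=\lfloor(z\cdot u_j\bmod md)/d\rfloor$. Adding $au_j$ to $z$ changes $z\cdot u_j$ by $ad$, which gives (a). Adding $au_i$ changes it by less than $d$, which gives (b). □

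We write $[b,a]_j$ for $b+au_j$, and call $b$ a *$j$-base* if $\chi_j(b)=0$.

### 5.2 The Hard Instance

Let $Z_1,\dots,Z_p$ be instances of Lemma 12 with dimensions $d_1,\dots,d_p$, chosen later, and with $q_1,\dots,q_p$ colorings. Let $Z_{p+1}$ be the cyclic group of order $q_{p+1}=200p$, and put $\mathcal Z=Z_1\times\dots\times Z_{p+1}$.

The input consists of independent random tables $F_0,\dots,F_p$. The table $F_0$ is one uniform element of $[q_1]$. For $t\ge1$, the table $F_t$ has an independent uniform entry in $[q_{t+1}]$ at each *address* $(z_{<t},j,b)$. Here $z_{<t}\in Z_1\times\dots\times Z_{t-1}$, $j\in[q_t]$, and $b\in Z_t$ is a $j$-base. The number of addresses is $N_t=q_t|Z_1|\cdots|Z_t|/m$.

Each $z\in\mathcal Z$ has *pointers* $j_t$, colors $a_t$ and addresses $\alpha_t$, defined recursively by
$$j_1=F_0,\qquad z_t=[b_t,a_t]_{j_t},\qquad\alpha_t=(z_{<t},j_t,b_t),\qquad j_{t+1}=F_t(\alpha_t).$$
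The pointer $j_t$ depends on $z$ only through $z_{<t}$, and the color $a_t$ only through $z_{\le t}$.

The directed graph has layers $U_1,\dots,U_p,U'_p,\dots,U'_1$, each a copy of $\mathcal Z$. Its arcs come in $p$ stages.

**Stage $t<p$.** Take an address $(z_{<t},j,b)$ with entry $j'$, a live color $a$, a $j'$-base $b'\in Z_{t+1}$, a suffix $z_{>t+1}$, and $\kappa\in\{1,4\}$. These define a *$\kappa$-pair*
$$\text{outer}=\big(z_{<t},[b,\kappa]_j,[b',a]_{j'},z_{>t+1}\big),\qquad\text{inner}=\big(z_{<t},[b,a]_j,[b',\kappa]_{j'},z_{>t+1}\big).$$
A 1-pair gives an arc from its outer end in $U_t$ to its inner end in $U_{t+1}$. A 4-pair gives an arc from its inner end in $U'_{t+1}$ to its outer end in $U'_t$.

**Stage $p$.** For each address $(z_{<p},j,b)$ with entry $j'$, and each $r\in Z_{p+1}$, there is an arc from $(z_{<p},[b,1]_j,r)\in U_p$ to $(z_{<p},[b,4]_j,r+j')\in U'_p$.

A pair or arc of stage $t$ is *true* if its index $j$ equals the pointer $j_t$ of its prefix. For $\kappa\in\{1,4\}$ put
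$$\begin{aligned}
A_t^\kappa&=\{z:\ a_1,\dots,a_{t-1}\text{ are live and }a_t=\kappa\},\\
D_t^\kappa&=\{z:\ \text{for some }s<t,\ a_1,\dots,a_{s-1}\text{ are live and }|a_s-\kappa|\le1\},
\end{aligned}$$
and let $R_t^\kappa=A_t^\kappa\cup D_t^\kappa$. The *sources* are $A_1^1\subseteq U_1$ and the *sinks* are $A_1^4\subseteq U'_1$. An arc is *special* if it is a true arc of stage $p$ with its tail in $A_p^1$.

**Lemma 13.** *There are $f\ge|\mathcal Z|/(24p)$ special arcs, and they extend to $f$ vertex-disjoint paths from sources to sinks. There is also a vertex set $R$ that contains every source, contains no sink, and is left only by special arcs.*

*Proof.* The special arcs form a bijection from $A_p^1$ to $A_p^4$. For fixed tables and uniform $z$, the colors $a_1,\dots,a_p$ are independent and uniform. So $f=|\mathcal Z|(1-6/m)^{p-1}/m\ge|\mathcal Z|/(24p)$.

For $t<p$, each $z\in A_{t+1}^\kappa$ is the inner end of the true $\kappa$-pair with address $\alpha_t$, color $a=a_t$ and base $b'=b_{t+1}$. The outer end of this pair lies in $A_t^\kappa$. The outer end of a true $\kappa$-pair determines $j$ and $b$, hence $j'$, and hence $a$ and $b'$. So different points $z$ have different outer ends. Following these pairs down to the first layer on both sides gives the disjoint paths.

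We claim that if the outer end of any $\kappa$-pair of stage $t$ lies in $R_t^\kappa$, then its inner end lies in $R_{t+1}^\kappa$. The two ends share $z_{<t}$, and so they share $a_1,\dots,a_{t-1}$ and $j_t$. There are three cases.

- If the outer end is in $D_t^\kappa$, the inner end is in $D_{t+1}^\kappa$.
- If the outer end is in $A_t^\kappa$ and the pair is not true, Lemma 12(b) shows that the inner end has $|a_t-\kappa|\le1$. So it is in $D_{t+1}^\kappa$.
- If the outer end is in $A_t^\kappa$ and the pair is true, the inner end has $a_t=a$, $j_{t+1}=j'$ and $a_{t+1}=\kappa$. So it is in $A_{t+1}^\kappa$.

The argument of the first two cases also applies to a non-special arc of stage $p$ with its tail in $R_p^1$. It shows that the first non-live color of the head is at most 2, so the head is not in $R_p^4$.

Let $R$ consist of the sets $R_t^1\subseteq U_t$ and the sets $U'_t\setminus R_t^4$. The claim for $\kappa=1$, its contrapositive for $\kappa=4$, and the last paragraph show that only special arcs leave $R$. □

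We pass to matching in the usual way. Each vertex $v$ gets two copies $v_L$ and $v_R$, and each arc $uv$ gives an edge $u_Lv_R$. Each *nonterminal* $v$, meaning neither a source nor a sink, gives an edge $v_Lv_R$. The resulting bipartite graph has $n=4p|\mathcal Z|$ vertices.

**Lemma 14.** *Every $(1-1/(100p^2))$-approximate maximum matching contains the edges of at least $|\mathcal Z|/(48p)$ special arcs.*

*Proof.* Let $n_0$ be the number of nonterminals. Augmenting the edges $v_Lv_R$ along the disjoint paths gives a matching of size $n_0+f\le2p|\mathcal Z|$. So an approximate matching has size at least $n_0+f-|\mathcal Z|/(50p)$.

For each nonterminal $v$, take $v_R$ if $v\in R$ and take $v_L$ otherwise. By Lemma 13, these $n_0$ vertices cover all non-special edges. Hence the matching has at least $f-|\mathcal Z|/(50p)\ge|\mathcal Z|/(48p)$ special edges. □

### 5.3 One Pointer per Pass

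For $t\ge1$, player $t$ holds $F_t$ and produces the edges of stage $t$. Player 0 holds $F_0$ and produces the edges $v_Lv_R$. The stream lists the edges of players $p,p-1,\dots,0$, in this order.

A deterministic $p$-pass algorithm with $s$ bits of memory gives a protocol in which each player, after its part of each pass, writes the memory state on a blackboard. The transcript has at most $s'=p(p+1)s$ bits. For $1\le t\le p$, let $\pi_t$ be the transcript up to and including the message of player $t$ in pass $t$. Let $\pi_{p+1}$ be the whole transcript.

Let $z\in\mathcal Z$ be uniform and independent of the tables, and put $\beta=\sqrt{s'/\min_tN_t}$.

**Lemma 15.** *For $1\le t\le p+1$, the law of $(\pi_t,z,j_t)$ is within total variation distance $(t-1)\beta$ of the law of $(\pi_t,z,j)$, where $j\in[q_t]$ is uniform and independent of $(\pi_t,z)$.*

*Proof.* For $t=1$ this holds because player 0 has not yet spoken. Assume it for some $t\le p$.

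Let $\delta(\pi,\alpha)\in[0,1]$ be the distance from uniform of $F_t(\alpha)$ conditioned on $\pi_t=\pi$. The entries of $F_t$ are independent, so
$$\sum_\alpha I(F_t(\alpha);\pi_t)\le I(F_t;\pi_t)\le s'.$$
Pinsker's inequality and concavity give $\mathbb E\,\delta(\pi_t,\alpha)\le\beta$ for a uniform address $\alpha$ independent of $\pi_t$.

If $j_t$ is replaced by an independent uniform index, then $\alpha_t$ becomes such an address, by Lemma 12(a). The induction hypothesis therefore gives $\mathbb E\,\delta(\pi_t,\alpha_t)\le t\beta$.

Now condition on $\pi_t$, on $z$, and on all tables other than $F_t$. This determines $\alpha_t$. It also determines $\pi_{t+1}$, because player $t$ does not speak between the end of $\pi_t$ and the end of $\pi_{t+1}$. By the rectangle property of protocols, the tables remain independent given $\pi_t$. So the conditional law of $j_{t+1}=F_t(\alpha_t)$ is at distance $\delta(\pi_t,\alpha_t)$ from uniform. Averaging proves the statement for $t+1$. □

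**Theorem 16.** *Fix $p\ge1$. Suppose a randomized $p$-pass algorithm outputs a $(1-1/(100p^2))$-approximate maximum matching in bipartite graphs with probability at least $2/3$. Then for infinitely many $n$ it uses $n^{1+\Omega(1/(\log\log n)^{2p})}$ bits of memory, where the implied constant depends on $p$. Hence a semi-streaming $(1-\varepsilon)$-approximation needs $\Omega(\varepsilon^{-1/2})$ passes.*

*Proof.* Fix the random bits so that the algorithm succeeds with probability at least $2/3$ over the tables. We use its output to guess $j_{p+1}$ from $(\pi_{p+1},z)$. View $z$ as a vertex of $U_p$. If $z_L$ is matched to a copy of a vertex of $U'_p$ with last coordinate $r'$, guess $r'-z_{p+1}$.

The guess is correct whenever $z_L$ is matched by a special edge. By Lemma 14 this has probability at least $1/(72p)$. By Lemma 15, any guess is correct with probability at most $1/(200p)+p\beta$. Hence $\beta\ge1/(200p^2)$, that is, $s=\Omega(\min_tN_t)$. From here on, constants may depend on $p$.

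Let $d$ be large, and put $d_t=d\,\lceil\ln^2d\rceil^{p-t}$. Then $\ln|Z_t|=O(d_t\ln d)$, and so
$$\ln\big(|Z_{t+1}|\cdots|Z_{p+1}|\big)=O(d_t/\ln d),\qquad\text{whereas}\qquad\ln q_t=\Omega(d_t).$$
Therefore
$$\frac{N_t}{|\mathcal Z|}=\frac{q_t}{m\,|Z_{t+1}|\cdots|Z_{p+1}|}\ge e^{\Omega(d)}\qquad\text{for every }t,$$
and $s\ge n\,e^{\Omega(d)}$. Finally, $d\le\ln n=O(d\ln^{2p}d)$, which gives $d=\Omega(\ln n/(\ln\ln n)^{2p})$. □

## 6 Extensions: More Space and Edge Deletions

Ahn and Guha [2] showed that $O(p/\varepsilon)$ passes suffice with about $n^{1+1/p}$ space. Taking $h=\lceil\log_2p\rceil$ in Theorem 11 improves the dependence on $p$ exponentially.

**Corollary 17** (Theorem 11). *For $2\le p\le\log_2n$, MWM can be $(1-\varepsilon)$-approximated in $O(\varepsilon^{-1}\log p)$ passes and $n^{1+1/p}\mathrm{poly}(\log n,1/\varepsilon)$ space.*

In a *dynamic* stream, edges are inserted and deleted, and each update carries the weight of its edge. Here even a constant-factor approximation needs $\Omega(\log\log n)$ passes in semi-streaming space [4]. So the dependence on $n$ in the next result is optimal.

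**Corollary 18** (Theorem 11). *For integer weights in $[1,n^{O(1)}]$, MWM can be $(1-\varepsilon)$-approximated in dynamic streams in $O(\varepsilon^{-1}\log\log n)$ passes and $n\cdot\mathrm{poly}(\log n,1/\varepsilon)$ space.*

*Proof.* Algorithm 2 uses a pass in only two ways. It adds the contribution of an edge to counters, and a deletion can subtract that contribution. It also collects the edges that pass a test fixed before the pass, and their number has a known bound $s$. These edges form an $s$-sparse vector of polynomial length, which can be recovered from $O(s)$ linear measurements of $O(\log n)$ bits each.

The final sample must use the same coin for every update of a given edge. We take $O(\log n)$-wise independent coins, which can be stored. The Chernoff bounds in the proof of Theorem 11 still hold for them, with polynomially small failure probability [26]. □

## References

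[1] K. J. Ahn and S. Guha. Linear programming in the semi-streaming model with application to the maximum matching problem. arXiv:1104.2315, 2011.

[2] K. J. Ahn and S. Guha. Access to data and number of iterations: dual primal algorithms for maximum matching under resource constraints. *ACM Trans. Parallel Comput.*, 2018.

[3] S. Assadi. A simple $(1-\varepsilon)$-approximation semi-streaming algorithm for maximum (weight) matching. SOSA 2024; *TheoretiCS*, 2025.

[4] S. Assadi, S. Behnezhad, C. Konrad, K. K. Naidu and J. Sundaresan. Settling the pass complexity of approximate matchings in dynamic graph streams. arXiv:2407.21005, 2024.

[5] S. Assadi, A. Jambulapati, Y. Jin, A. Sidford and K. Tian. Semi-streaming bipartite matching in fewer passes and optimal space. SODA 2022.

[6] S. Assadi, M. Jiang and M. Xiang. Semi-streaming matching in a single pass II: greedy is optimal. arXiv:2607.14656, 2026.

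[7] S. Assadi, C. Konrad, K. K. Naidu and J. Sundaresan. $O(\log\log n)$ passes is optimal for semi-streaming maximal independent set. STOC 2024.

[8] S. Assadi, S. C. Liu and R. E. Tarjan. An auction algorithm for bipartite matching in streaming and massively parallel computation models. SOSA 2021.

[9] S. Assadi and J. Sundaresan. Hidden permutations to the rescue: multi-pass semi-streaming lower bounds for approximate matchings. arXiv:2310.05728, 2023.

[10] A. Bernstein, J. Chen, A. Dudeja, Z. Langley, A. Sidford and T.-W. Tu. Matching composition and efficient weight reduction in dynamic matching. SODA 2025.

[11] A. Chambolle and T. Pock. A first-order primal-dual algorithm for convex problems with applications to imaging. *J. Math. Imaging Vision*, 2011.

[12] J. Chen. Faster semi-streaming and dynamic approximate maximum weight matchings in general graphs: a unified framework. arXiv:2611.02105, 2026.

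[13] M. Crouch and D. M. Stubbs. Improved streaming algorithms for weighted matching, via unweighted matching. APPROX 2014.

[14] A. Czumaj, J. Łącki, A. Mądry, S. Mitrović, K. Onak and P. Sankowski. Round compression for parallel matching algorithms. STOC 2018.

[15] J. Edmonds. Maximum matching and a polyhedron with 0,1-vertices. *J. Res. Nat. Bur. Standards B*, 1965.

[16] J. Feigenbaum, S. Kannan, A. McGregor, S. Suri and J. Zhang. On graph problems in a semi-streaming model. *Theoret. Comput. Sci.*, 2005.

[17] E. Fischer, E. Lehman, I. Newman, S. Raskhodnikova, R. Rubinfeld and A. Samorodnitsky. Monotonicity testing over general poset domains. STOC 2002.

[18] M. Ghaffari, T. Gouleakis, C. Konrad, S. Mitrović and R. Rubinfeld. Improved massively parallel computation algorithms for MIS, matching, and vertex cover. PODC 2018.

[19] A. Goel, M. Kapralov and S. Khanna. On the communication and streaming complexity of maximum bipartite matching. SODA 2012.

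[20] V. Guruswami and K. Onak. Superlinear lower bounds for multipass graph processing. *Algorithmica*, 2016.

[21] C. Konrad and K. K. Naidu. An unconditional lower bound for two-pass streaming algorithms for maximum matching approximation. SODA 2024.

[22] Y. P. Liu, K. Naidu, H.-A. Nguyen and J. Sundaresan. An unconditional space-approximation lower bound for semi-streaming matching. arXiv:2610.36577, 2026.

[23] N. Nisan and A. Wigderson. Rounds in communication complexity revisited. *SIAM J. Comput.*, 1993.

[24] A. Paz and G. Schwartzman. A $(2+\varepsilon)$-approximation for maximum weight matching in the semi-streaming model. SODA 2017.

[25] A. Rakhlin and K. Sridharan. Optimization, learning, and games with predictable sequences. NIPS 2013.

[26] J. P. Schmidt, A. Siegel and A. Srinivasan. Chernoff–Hoeffding bounds for applications with limited independence. *SIAM J. Discrete Math.*, 1995.

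[27] T. Terao. Improved pass complexity for semi-streaming matching in general graphs via budgeted price approach. arXiv:2610.22718, 2026.
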